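\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\et}{\text{\'et}}
\newcommand{\Hb}{\overline H}

\begin{document}

\title[Zero-cycles and unramified cohomology]{Zero-cycles and unramified cohomology over field extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
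Kahn asked whether unramified cohomology, taken over all extensions of the ground field, computes the torsion order of a smooth projective variety. He proved this for surfaces.
We show that a smooth complex projective threefold with $\CH_0=\Z$ has an integral decomposition of the diagonal if and only if its unramified cohomology in degree four is universally trivial and its intermediate Jacobian is a direct factor of a product of Jacobians.
In particular, the two integers in Kahn's question have the same prime divisors for all such threefolds with $b_3\leq 6$.
In arbitrary dimension, we prove that every nonzero zero-cycle class modulo $2$ on a smooth projective variety over $\C((t))$ is detected by an unramified symbol over a field extension.
These are partial answers: Kahn's question is not settled in general.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety with $\CH_0(X)=\Z$ and let $x\in X(\C)$.
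By Bloch--Srinivas \cite{BS}, there are an integer $N>0$, a closed subset $D\subsetneq X$ and a cycle $Z$ supported on $D\times X$ with
\begin{align}\label{eq:dec}
N\Delta_X=N(X\times x)+Z\quad\text{in }\CH_{\dim X}(X\times X).
\end{align}
The least such $N$ is the torsion order $\Tor(X)$, and $X$ has a decomposition of the diagonal if $\Tor(X)=1$.
For a field extension $K/\C$, put
$$
\Hb^i_{nr}(X_K)\coloneqq\operatorname{coker}\bigl(H^i(K,\Q/\Z(i-1))\longrightarrow H^i_{nr}(X_K,\Q/\Z(i-1))\bigr).
$$
Let $e_i(X)$ be the least positive integer that kills $\Hb^i_{nr}(X_K)$ for all $K$.
We have
\begin{align}\label{eq:divides}
e_i(X)\mid e_{i+1}(X)\mid \Tor(X),
\end{align}
see \cite[\S 2.1]{kahn17}.
Let $e(X)$ be the least common multiple of the $e_i(X)$.

By a theorem of Merkurjev \cite{merkurjev}, $\Tor(X)=1$ if and only if the unramified elements of every cycle module are constant; see also \cite{ACTP}.
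The following question asks whether the single cycle module given by Galois cohomology is enough.

\begin{question}[Kahn {\cite[\S 2.2]{kahn17}}]\label{q:kahn}
Is $\Tor(X)=e(X)$?
\end{question}

Kahn proved that the answer is positive if $\dim X\leq 2$. For surfaces with $e(X)=1$, this is also contained in \cite{ACTP,voisin17}.
This paper gives a partial answer in dimension three, and an answer to the analogous question for individual zero-cycles modulo $2$ over $\C((t))$ in all dimensions.

\subsection{Threefolds}
Let $\Tor_{\coh}(X)$ be the least $N>0$ for which an identity of the form \eqref{eq:dec} holds in $H^\ast(X\times X,\Z)$. It divides $\Tor(X)$.
Voisin characterized the rationally connected threefolds with $\Tor_{\coh}(X)=1$, and showed for cubic threefolds that this condition implies $\Tor(X)=1$, see \cite{voisin15,voisin17}.
Our first result controls the difference between the two conditions for arbitrary threefolds.
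We write $A_0\subset \CH_0$ for the subgroup of classes of degree zero.

\begin{theorem}\label{thm:boundary}
Let $X$ be a smooth complex projective threefold with $\CH_0(X)=\Z$.
For every field extension $K/\C$, there is a natural map
$$
\partial\colon \Hb^4_{nr}(X_K)\longrightarrow A_0(X_K)
$$
whose kernel and cokernel are killed by $\Tor_{\coh}(X)$.
\end{theorem}

The map $\partial$ comes from the comparison of Zariski and \'etale motivic cohomology.
The relation between $H^4_{nr}$ and torsion cycles of codimension three was studied over $\C$ by Voisin \cite{voisin12}; see also \cite{kahn12}.
The point of Theorem \ref{thm:boundary} is that a cohomological decomposition of the diagonal makes $\partial$ bijective over every field.

For $X$ as above, the intermediate Jacobian $J$ is a principally polarized abelian variety of dimension $g=b_3(X)/2$.
Let $\nu(X)$ be the least positive integer $n$ such that $n\cdot\id_J$ factors through a product of Jacobians of smooth projective curves.

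\begin{theorem}\label{thm:threefold}
Let $X$ be a smooth complex projective threefold with $\CH_0(X)=\Z$ and let $\ell$ be a prime.
\begin{enumerate}
\item The prime $\ell$ divides $\Tor(X)$ if and only if it divides $\nu(X)e_4(X)$.\label{item:primes}
\item If $\ell\nmid \nu(X)e_3(X)$, then $\Tor(X)$, $e(X)$ and $e_4(X)$ have the same $\ell$-adic valuation.\label{item:exponent}
\end{enumerate}
\end{theorem}

This gives a complete list of obstructions to a decomposition of the diagonal in dimension three.

\begin{corollary}\label{cor:criterion}
A smooth complex projective threefold $X$ with $\CH_0(X)=\Z$ has a decomposition of the diagonal if and only if $\Hb^4_{nr}(X_K)=0$ for all $K/\C$ and $J$ is a direct factor of a product of Jacobians.
\end{corollary}

For small $g$, and at large primes, the condition on $J$ is automatic.

\begin{corollary}\label{cor:small}
In the notation of Theorem \ref{thm:threefold}, assume that $g\leq 3$ or $\ell\geq g$.
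Then $\ell$ divides $\Tor(X)$ if and only if it divides $e(X)$.
\end{corollary}

\subsection{Varieties over strictly local fields}
Let $X$ be a smooth projective variety over a field $K$ of characteristic zero.
For each extension $F/K$, evaluation and corestriction define a pairing
\begin{align}\label{eq:pairing}
\langle-,-\rangle\colon H^i_{nr}(X_F,\Z/2)\times \CH_0(X)/2\longrightarrow H^i(F,\Z/2).
\end{align}
The analogue of Question \ref{q:kahn} for individual cycles asks whether these pairings detect every nonzero class.
Over $K=\C((t))$, the cycle class map on zero-cycles can fail to be injective already for surfaces, by Esnault--Wittenberg \cite{EW}.
Nevertheless, we have the following.

\begin{theorem}\label{thm:local}
Let $k$ be an algebraically closed field of characteristic zero and let $X$ be a smooth projective geometrically connected variety over $K=k((t))$.
Let $z\in \CH_0(X)/2$ be nonzero.
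Then there are a field extension $F/K$, a symbol $h\in H^n(F,\Z/2)$ for some $n$, and a function $f\in F(X)^\ast$, such that
$$
h\cup (f)\in H^{n+1}_{nr}(X_F,\Z/2)\quad\text{and}\quad \langle h\cup(f),z\rangle\neq 0 .
$$
\end{theorem}

There is no assumption on the dimension or the geometry of $X$.
We use a theorem of Saito--Sato \cite{SS} to detect $z$ by a vertical divisor on a model of $X$, and Hoffmann's embedding theorem for quadratic forms \cite{hoffmann} to turn this divisor into an unramified class.

\subsection{What is not proved}
Our results fall short of a full answer to Question \ref{q:kahn}, even for threefolds.
We do not know whether the primes dividing $\nu(X)$ always divide $e(X)$, and we do not determine the exponent in $\Tor(X)$ of a prime dividing $\nu(X)e_3(X)$.
The proof of Theorem \ref{thm:local} works only modulo $2$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} lists the results that we quote.
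Theorem \ref{thm:boundary} is proved in Section \ref{sec:boundary} by a divisibility argument in Lichtenbaum cohomology.
In Section \ref{sec:threefold} we deduce Theorem \ref{thm:threefold} and its corollaries.
Section \ref{sec:local}, which is independent of the two preceding sections, contains the proof of Theorem \ref{thm:local}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
All fields have characteristic zero, and varieties are integral.
For $Y$ smooth over a field, $\mathcal H^i(A)$ is the Zariski sheaf associated to \'etale cohomology with coefficients in $A$, and $H^i_{nr}(Y,A)=H^0(Y,\mathcal H^i(A))$.
The integral cohomology of a complex variety is its singular cohomology. We omit Tate twists from morphisms of Hodge structures.

\subsection{Lichtenbaum cohomology}
Let $Y$ be smooth over a field and put $H^i_L(Y,\Z(n))\coloneqq H^i(Y_\et,\Z(n))$.
A summary of the properties of these groups can be found in \cite[Appendix C]{CTS}.
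By Geisser--Levine \cite{GL}, we have $\Z/m(n)_\et\simeq\mu_m^{\otimes n}$.
The coefficient sequence therefore gives an injection
\begin{align}\label{eq:bockstein}
H^i_L(Y,\Z(n))/m\hookrightarrow H^i(Y_\et,\mu_m^{\otimes n}),
\end{align}
which for $i=2n$ is compatible with the cycle class maps from $\CH^n(Y)$.

Let $\pi\colon Y_\et\to Y_{\mathrm{Zar}}$ be the change of sites.
The theorem of Rost and Voevodsky \cite{voe11} gives $\Z(3)\simeq\tau_{\leq 4}R\pi_\ast\Z(3)_\et$.
Moreover, $R^5\pi_\ast\Z(3)_\et\simeq\mathcal H^4(\Q/\Z(3))$, because $R^i\pi_\ast\Q(3)_\et=0$ for $i>3$.
The truncation triangle thus yields an exact sequence
\begin{align}\label{eq:sequence}
H^5_L(Y,\Z(3))\xrightarrow{\ \rho\ } H^4_{nr}(Y,\Q/\Z(3))\xrightarrow{\ \partial\ }\CH^3(Y)\xrightarrow{\ c\ }H^6_L(Y,\Z(3)).
\end{align}
The truncation triangle is a triangle of homotopy invariant complexes with transfers.
Hence \eqref{eq:sequence} is functorial for morphisms of the motive $M(Y)$ in Voevodsky's category $\DM$, see \cite{MVW}.

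\subsection{Correspondences}\label{subsec:corr}
Let $X$ be a smooth projective threefold over a finitely generated extension $K$ of $\C$.
We use the category $\DM_\et(K)$ of \'etale motives with integral coefficients and the additive tensor functor $\DM(K)\to\DM_\et(K)$, $M\mapsto M_\et$, see \cite{CD}.
Lichtenbaum cohomology is represented in $\DM_\et(K)$, see \cite[\S 7.1]{CD}.
In both categories, the dual of $M(X)$ is $M(X)(-3)[-6]$.
For $U$ smooth over $K$, we thus have compatible identifications
\begin{align}\label{eq:hom}
\begin{split}
\Hom(M(U),M(X))&=\CH^3(U\times X),\\
\Hom(M(U)_\et,M(X)_\et)&=H^6_L(U\times X,\Z(3)).
\end{split}
\end{align}
A class $\gamma\in \CH^3(X\times X)$ is an endomorphism of $M(X)$.
It acts on $\CH_0(X)=\Hom(\Z,M(X))$ by $\gamma_\ast z=\gamma\circ z$, and on the sequence \eqref{eq:sequence} for $Y=X$ by precomposition, denoted $\gamma^\ast$.
In the same way, every class in $H^6_L(X\times X,\Z(3))$, algebraic or not, acts on the Lichtenbaum cohomology of $X$.

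If $\gamma$ is supported on $D\times X$ with $D\subsetneq X$ closed, then its composite with $M(X\setminus D)\to M(X)$ vanishes by \eqref{eq:hom}.
Zero-cycles can be moved off $D$, and unramified classes are determined by their restriction to $X\setminus D$.
So $\gamma_\ast=0$ on $\CH_0(X)$ and $\gamma^\ast=0$ on unramified cohomology.
For $x\in X(K)$, the correspondence $X\times x$ factors through $M(\Spec K)$. It therefore acts as zero on $A_0(X)$ and on $\Hb^4_{nr}(X)$.

Finally, for a smooth complex projective variety $X$ with $\CH_0(X)=\Z$, the torsion order is the least positive integer that kills $A_0(X_K)$ for all $K/\C$, see \cite[\S 1]{kahn17}.

\subsection{Quadratic forms}\label{subsec:forms}
An $n$-fold Pfister form $\langle\langle c_1,\dots,c_n\rangle\rangle$ over a field $\kappa$ is isotropic if and only if the symbol $(c_1)\cup\dots\cup(c_n)\in H^n(\kappa,\Z/2)$ vanishes.
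This follows from Elman--Lam \cite{EL} and Voevodsky \cite{voe03}.
We also need the following.

\begin{theorem}[Hoffmann {\cite[Main Lemma]{hoffmann}}]\label{thm:hoffmann}
Let $q$ be an anisotropic quadratic form over a field $\kappa$.
Then there are a field extension $\Lambda/\kappa$ and an anisotropic Pfister form over $\Lambda$ which has a subform similar to $q_\Lambda$.
\end{theorem}

\section{Proof of Theorem \ref{thm:boundary}}\label{sec:boundary}

We use that a homologically trivial cycle is divisible by every positive integer in Lichtenbaum cohomology, cf.\ Rosenschon--Srinivas \cite{RS}.
\'Etale motivic correspondences were previously applied to the Rost nilpotence problem by Rosenschon--Sawant \cite{RSa}.

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Consider \eqref{eq:sequence} for $Y=X_K$.
The image of $\partial$ is torsion and so lies in $A_0(X_K)$.
The map $\partial$ kills constant classes, because $\CH^3(\Spec K)=0$.
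This defines the map in the theorem.
Its source and target commute with filtered unions of fields, so we may assume that $K$ is finitely generated over $\C$.

Put $N\coloneqq\Tor(X)$ and $m\coloneqq\Tor_{\coh}(X)$.
There is a cycle $Z$, supported on $D\times X$ for some closed subset $D\subsetneq X$, such that
$$
\gamma\coloneqq m\Delta_X-m(X\times x)-Z\in\CH^3(X\times X)
$$
has class zero in $H^6(X\times X,\Z)$.
By Section \ref{subsec:corr},
\begin{align}\label{eq:acts}
\gamma_\ast=m\ \text{ on }A_0(X_K)\quad\text{and}\quad\gamma^\ast=m\ \text{ on }\Hb^4_{nr}(X_K).
\end{align}
The class of $\gamma$ with coefficients in $\mu_N^{\otimes3}$ is zero as well.
By \eqref{eq:bockstein}, there is $\gamma'\in H^6_L(X\times X,\Z(3))$ with
$$
c(\gamma)=N\gamma'.
$$
We use the same letters for the base changes of $\gamma$ and $\gamma'$ to $K$.

Let $z\in A_0(X_K)$. Since $Nz=0$, we get from \eqref{eq:acts} that
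$$
c(mz)=c(\gamma)_\ast c(z)=N\gamma'_\ast c(z)=\gamma'_\ast c(Nz)=0.
$$
By \eqref{eq:sequence}, $mz$ lies in the image of $\partial$. Thus $m$ kills the cokernel.

Let $u\in H^4_{nr}(X_K,\Q/\Z(3))$ with $\partial u=0$.
By \eqref{eq:sequence}, $u=\rho(y)$ for some $y\in H^5_L(X_K,\Z(3))$. Then
$$
\gamma^\ast u=\rho(c(\gamma)^\ast y)=N\rho(\gamma'^\ast y).
$$
This class vanishes in $\Hb^4_{nr}(X_K)$, which is killed by $N$, see \eqref{eq:divides}.
By \eqref{eq:acts}, $mu$ vanishes in $\Hb^4_{nr}(X_K)$. Thus $m$ kills the kernel.
\end{proof}

\section{Proof of Theorem \ref{thm:threefold}}\label{sec:threefold}

In this section, $X$ is a smooth complex projective threefold with $\CH_0(X)=\Z$.
Then $H^i(X,\mathcal O_X)=0$ for $i>0$ by \cite{BS}.
Put $H\coloneqq H^3(X,\Z)/\text{torsion}$.
Consider the integers $n$ for which $n\cdot\id_H$ factors, as a morphism of Hodge structures, through $H^1(C,\Z)$ for a smooth projective, possibly disconnected, curve $C$.
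They form an ideal, whose positive generator is $\nu(X)$.

\subsection{The intermediate Jacobian}
The arguments in this subsection are due to Voisin \cite{voisin15,voisin17}.
We give them in the form that we need, one prime at a time.

\begin{lemma}\label{lem:nu}
We have $\nu(X)=1$ if $g\leq 3$, and $\nu(X)\mid (g-1)!$ if $g\geq 1$.
Moreover, $\nu(X)\mid\Tor(X)^2$.
\end{lemma}
\begin{proof}
Every principally polarized abelian variety of dimension at most three is a product of Jacobians \cite{OU}. This proves the first claim.

Let $\theta$ be the class of the polarization.
Cup product with $\theta^{g-1}/(g-1)!$ is an isomorphism of Hodge structures $H^1(J,\Z)\to H^{2g-1}(J,\Z)$.
Write $\theta^{g-1}=\sum n_i\iota_{i\ast}[C_i]$ for morphisms $\iota_i\colon C_i\to J$ from smooth projective curves.
Cup product with $\theta^{g-1}$ equals $\sum n_i\iota_{i\ast}\iota_i^\ast$, and so factors through $\bigoplus H^1(C_i,\Z)$.
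This proves the second claim.

For the last claim, consider \eqref{eq:dec} with $N=\Tor(X)$.
By resolution of singularities, $Z=(j\times\id)_\ast\widetilde Z$, where $j\colon S\to X$ is a morphism from a smooth projective, possibly disconnected, surface and $\widetilde Z\in\CH_3(S\times X)$.
(If a component of $Z$ lies over a point or a curve, we take the product of a resolution of that image with a projective space.)
Both $Z_\ast=\widetilde Z_\ast j^\ast$ and $Z^\ast=j_\ast\widetilde Z^\ast$ act on $H$ as multiplication by $N$. Hence
$$
N^2\cdot\id_H=\widetilde Z_\ast\circ(j^\ast j_\ast)\circ\widetilde Z^\ast .
$$
The map $j^\ast j_\ast\colon H^1(S,\Z)\to H^3(S,\Z)$ is induced by the one-cycle $(j\times j)^\ast\Delta_X$ on $S\times S$.
It therefore factors through the first cohomology of the normalization of the support of this cycle.
\end{proof}

\begin{lemma}\label{lem:coh}
If a prime $\ell$ does not divide $\nu(X)e_3(X)$, then it does not divide $\Tor_{\coh}(X)$.
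\end{lemma}
\begin{proof}
We use the following theorem of Colliot-Th\'el\`ene--Voisin \cite[Th\'eor\`eme 1.1]{CTV}: if $Y$ is a smooth complex projective variety with $\CH_0(Y)$ supported in dimension at most two, then $H^3_{nr}(Y,\Q/\Z(2))$ is isomorphic to the group of integral Hodge classes in $H^4(Y,\Z)$ modulo algebraic classes.

By \eqref{eq:divides}, $\ell$ divides neither $e_1(X)$ nor $e_2(X)$.
The groups $\Hb^1_{nr}(X)$ and $\Hb^2_{nr}(X)$ surject onto the torsion subgroups of $H^2(X,\Z)$ and $H^3(X,\Z)$, respectively.
By Poincar\'e duality, the modules $H^i\coloneqq H^i(X,\Z_{(\ell)})$ are thus all free, and $H^1=H^5=0$.
The module $H^2$ is spanned by divisor classes.
The module $H^4$ consists of Hodge classes, and is spanned by classes of curves by the theorem just quoted.

Write $[\Delta_X]=\sum\delta_i$ with $\delta_i\in H^i\otimes H^{6-i}$.
Call a class vertical if it is a $\Z_{(\ell)}$-linear combination of classes of subvarieties of $X\times X$ that do not dominate the first factor.
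Then $\delta_0=[X\times x]$, and $\delta_2,\delta_4,\delta_6$ are vertical.

Choose morphisms of Hodge structures $a\colon H\to H^1(C,\Z)$ and $b\colon H^1(C,\Z)\to H$ with $ba=\nu(X)\cdot \id_H$.
They are induced by integral Hodge classes
$$
\alpha\in H^3(X,\Z)\otimes H^1(C,\Z)\quad\text{and}\quad\beta\in H^1(C,\Z)\otimes H^3(X,\Z).
$$
Let $C'$ be a component of $C$ and put $K=\C(C')$.
Since $H^3(K,\Q/\Z(2))=0$, the group $H^3_{nr}(X\times C',\Q/\Z(2))$ embeds into $\Hb^3_{nr}(X_K)$ and is killed by $e_3(X)$.
As $\CH_0(X\times C')$ is supported on $x\times C'$, it follows that $e_3(X)\alpha$ and $e_3(X)\beta$ are the classes of two-dimensional cycles $A$ and $B$.
The composite correspondence $B\circ A$ has class $e_3(X)^2\nu(X)\delta_3$.
It is supported on $D\times X$, where $D$ is the image in $X$ of the support of $A$. Since $\dim D\leq2$, the class $\delta_3$ is vertical.

We have shown that $[\Delta_X]-[X\times x]$ is vertical.
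Multiplication by a suitable integer prime to $\ell$ gives an identity of the form \eqref{eq:dec} in integral cohomology.
\end{proof}

\subsection{Proof of Theorem \ref{thm:threefold} and of its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:threefold}]
Assume that $\ell\nmid\nu(X)e_3(X)$.
By Lemma \ref{lem:coh} and Theorem \ref{thm:boundary}, the torsion groups $\Hb^4_{nr}(X_K)$ and $A_0(X_K)$ have isomorphic $\ell$-primary parts for all $K$.
Hence $e_4(X)$ and $\Tor(X)$ have the same $\ell$-adic valuation.
Since $e_4(X)\mid e(X)\mid\Tor(X)$, this proves item \eqref{item:exponent}.

If $\ell\mid\nu(X)e_4(X)$, then $\ell\mid\Tor(X)$ by \eqref{eq:divides} and Lemma \ref{lem:nu}.
If $\ell\nmid\nu(X)e_4(X)$, then $\ell\nmid e_3(X)$ by \eqref{eq:divides}, and item \eqref{item:exponent} shows that $\ell\nmid\Tor(X)$.
This proves item \eqref{item:primes}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:criterion} and \ref{cor:small}]
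By Theorem \ref{thm:threefold}, $\Tor(X)=1$ if and only if $\nu(X)=e_4(X)=1$. This is Corollary \ref{cor:criterion}.
If $g\leq3$ or $\ell\geq g$, then $\ell\nmid\nu(X)$ by Lemma \ref{lem:nu}.
Corollary \ref{cor:small} then follows from Theorem \ref{thm:threefold} and \eqref{eq:divides}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

\subsection{Generic divisors}
We call a projective scheme over a field anisotropic if all its closed points have even degree.
The two lemmas below are known; see Vishik \cite{vishik} for the anisotropy of generic divisors and Colliot-Th\'el\`ene--Levine \cite{CTL} for generic quadrics.
We include proofs because our schemes may be singular and non-reduced.

\begin{lemma}\label{lem:generic}
Let $Y$ be a projective scheme over a field $\kappa$ and let $L$ be a line bundle on $Y$, generated by sections $s_0,\dots,s_N$ with $N\geq1$.
Assume that $L$ has even degree over $\kappa$ on every integral curve in $Y$.
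Then the zero scheme of $s_0+\sum_{i\geq1}a_is_i$ is anisotropic over the rational function field $\kappa(a_1,\dots,a_N)$.
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the kernel of $\mathcal O_Y^{N+1}\to L$.
The universal zero scheme $I\subset Y\times\CP^N$ is the bundle $p\colon I\to Y$ of lines in $\mathcal S$, and the scheme in the lemma is the generic fibre of $I\to\CP^N$.
Let $\xi$ be the hyperplane class of $\CP^N$.
A closed point of degree $m$ on the generic fibre has a closure $W\subset I$ of dimension $N$ with $\deg(\xi^N\cap[W])=m$.
By the projective bundle formula \cite[Theorem 3.3]{fulton},
$$
[W]=\sum_{j=1}^N\xi^{j-1}\cap p^\ast y_j\quad\text{with }y_j\in\CH_j(Y).
$$
The total Segre class of $\mathcal S$ is $c(\mathcal S)^{-1}=1+c_1(L)$.
Pushing forward to $Y$, we get $m=\deg(c_1(L)\cap y_1)$, which is even.
\end{proof}

\begin{lemma}\label{lem:quadric}
Let $T\subset\CP^r_\kappa$ be an anisotropic subscheme defined by quadratic forms $q_0,\dots,q_M$ with $M\geq 1$.
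Then the quadratic form $q_0+\sum_{j\geq1}b_jq_j$ is anisotropic over the rational function field $\kappa'=\kappa(b_1,\dots,b_M)$.
\end{lemma}
\begin{proof}
Let $Y$ be the blow-up of $\CP^r_\kappa$ along $T$, with exceptional Cartier divisor $G$.
The $q_j$ generate the line bundle $L=\mathcal O(2)(-G)$ on $Y$.
For a curve $C\subset Y$, the intersection $G\cdot C$ is a zero-cycle class on $G$.
It has even degree, because $G$ maps to $T$.
So Lemma \ref{lem:generic} applies to $L$, and our form has no $\kappa'$-rational zero outside $T$.
A $\kappa'$-point of the projective scheme $T$ would specialize to a $\kappa$-point, and there is none.
\end{proof}

\subsection{Construction of the unramified class}
As in Colliot-Th\'el\`ene--Ojanguren \cite{CTO}, the class will be a symbol whose residues vanish because a Pfister form becomes isotropic.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Choose a regular projective flat model $\mathcal X$ of $X$ over $k[[t]]$ whose special fibre $Y$ has simple normal crossings support.
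Let $(Y_i)_{i\in I}$ be the reduced irreducible components of $Y$.
Represent $z$ by a zero-cycle and denote its closure in $\mathcal X$ by $\bar z$.

\emph{Step 1: a vertical divisor.}
By Saito--Sato \cite[Theorem 1.16]{SS}, the cycle class map $\CH_1(\mathcal X)/2\to H^{2\dim X}(\mathcal X_\et,\Z/2)$ is bijective; see also Bloch's appendix to \cite{EW}.
By proper base change, this says that
$$
\CH_1(\mathcal X)/2\longrightarrow(\Z/2)^I,\qquad w\longmapsto(w\cdot Y_i)_{i\in I}
$$
is an isomorphism.
The group $\CH_0(X)/2$ is the quotient of $\CH_1(\mathcal X)/2$ by the classes of curves in $Y$.
A linear form on $\CH_0(X)/2$ which is nonzero on $z$ thus gives a sum $E$ of some of the $Y_i$, such that
\begin{align}\label{eq:E}
\bar z\cdot E\ \text{ is odd}\quad\text{and}\quad C\cdot E\ \text{ is even for all curves }C\subset Y.
\end{align}

\emph{Step 2: a divisor with anisotropic reduction.}
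Choose a line bundle $\mathcal A$ on $\mathcal X$ such that $\mathcal L\coloneqq\mathcal O(E)\otimes\mathcal A^{\otimes2}$ is generated by sections $s_0,\dots,s_N$ with $N\geq1$.
Put $\kappa\coloneqq k(a_1,\dots,a_N)$ and let
$$
\mathcal D\subset\mathcal X\times_{k[[t]]}\kappa[[t]]
$$
be the zero scheme of $s\coloneqq s_0+\sum_{i\geq1}a_is_i$.
By \eqref{eq:E} and Lemma \ref{lem:generic}, the special fibre of $\mathcal D$ is anisotropic over $\kappa$.

\emph{Step 3: the symbol.}
Using a Veronese embedding, realize $\mathcal D$ as the subscheme of a projective space over $\kappa[[t]]$ defined by quadratic forms $q_0,\dots,q_M$ with $M\geq 1$.
Put $\kappa'\coloneqq\kappa(b_1,\dots,b_M)$ and consider the form $q\coloneqq q_0+\sum_{j\geq1}b_jq_j$ over $\kappa'[[t]]$.
Its reduction $\bar q$ modulo $t$ is anisotropic by Lemma \ref{lem:quadric}, and in particular nondegenerate.
So $q$ can be diagonalized with unit entries.
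Every unit of $\kappa'[[t]]$ is a constant times a square. Hence $q$ is isometric to the constant form $\bar q$.

By Theorem \ref{thm:hoffmann}, there are an extension $\Lambda/\kappa'$ and an anisotropic Pfister form $\varphi$ over $\Lambda$ with a subform similar to $\bar q_\Lambda$.
Its symbol $\bar h\in H^n(\Lambda,\Z/2)$ is nonzero, see Section \ref{subsec:forms}.
Let $F\coloneqq\Lambda((t))$ and let $h\in H^n(F,\Z/2)$ be the image of $\bar h$.
The form $q$ vanishes on $\mathcal D_F$. So $q$, and hence $\varphi$, is isotropic over the residue field of each point of $\mathcal D_F$.
Therefore
\begin{align}\label{eq:h-dies}
h_{F(y)}=0\quad\text{for all }y\in\mathcal D_F.
\end{align}

\emph{Step 4: the function.}
Let $1_E$ be the canonical section of $\mathcal O(E)$ and let $\sigma$ be a rational section of $\mathcal A$ which is regular and nonzero at the points of the support of $z$.
Put
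$$
f\coloneqq s/(1_E\otimes\sigma^{2})\in F(X)^\ast.
$$
The residue of $h\cup(f)$ at a codimension one point $y\in X_F$ is $v_y(f)\cdot h_{F(y)}$.
If $y\notin\mathcal D_F$, then $v_y(f)$ is even. If $y\in\mathcal D_F$, then \eqref{eq:h-dies} applies.
In both cases the residue vanishes, and so $h\cup(f)$ is unramified.

\emph{Step 5: evaluation.}
Let $P$ be a point in the support of $z$.
Its residue field is $k((t^{1/e}))$ for some $e\geq 1$, and $P$ extends to a morphism $\Spec k[[t^{1/e}]]\to\mathcal X$.
The base change $P_F$ is a single point, with residue field $F_P=\Lambda((t^{1/e}))$.
Let $y\in Y(k)$ be the specialization of $P$.
The $s_i(y)$ are not all zero, and $1,a_1,\dots,a_N$ are linearly independent over $k$. So $s$ does not vanish at $y$.
It follows that $f$ is a unit at $P_F$, and that the normalized valuation of $f(P_F)\in F_P^\ast$ is congruent to $\overline P\cdot E$ modulo $2$.
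Since $F_P/F$ is totally ramified, the same holds for the $t$-adic valuation of $N_{F_P/F}f(P_F)$.

Write $z=\sum n_PP$. By the projection formula,
$$
\langle h\cup(f),z\rangle=h\cup(\lambda),\quad\text{where }\lambda=\prod_P\bigl(N_{F_P/F}f(P_F)\bigr)^{n_P}\in F^\ast.
$$
The $t$-adic valuation of $\lambda$ is congruent to $\bar z\cdot E$ modulo $2$, and so it is odd by \eqref{eq:E}.
The residue of $h\cup(\lambda)$ at $t=0$ is therefore $\bar h\neq0$.
Hence $\langle h\cup(f),z\rangle\neq0$.
\end{proof}

\begin{thebibliography}{ACTP17}

\bibitem[ACTP17]{ACTP}
A.\ Auel, J.-L.\ Colliot-Th\'el\`ene and R.\ Parimala, {\em Universal unramified cohomology of cubic fourfolds containing a plane}, in: Brauer groups and obstruction problems, Progr.\ Math.\ \textbf{320}, Birkh\"auser, 2017, 29--55.

\bibitem[BS83]{BS}
S.\ Bloch and V.\ Srinivas, {\em Remarks on correspondences and algebraic cycles}, Amer.\ J.\ Math.\ \textbf{105} (1983), 1235--1253.

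\bibitem[CD16]{CD}
D.-C.\ Cisinski and F.\ D\'eglise, {\em \'Etale motives}, Compos.\ Math.\ \textbf{152} (2016), 556--666.

\bibitem[CTL10]{CTL}
J.-L.\ Colliot-Th\'el\`ene and M.\ Levine, {\em Une version du th\'eor\`eme d'Amer et Brumer pour les z\'ero-cycles}, in: Quadratic forms, linear algebraic groups, and cohomology, Dev.\ Math.\ \textbf{18}, Springer, 2010, 215--223.

\bibitem[CTO89]{CTO}
J.-L.\ Colliot-Th\'el\`ene and M.\ Ojanguren, {\em Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent.\ Math.\ \textbf{97} (1989), 141--158.

\bibitem[CTS26]{CTS}
J.-L.\ Colliot-Th\'el\`ene and S.\ Schreieder, {\em Divisibility phenomena in motivic Bloch--Ogus theory}, Preprint 2026, arXiv:2605.22494.

\bibitem[CTV12]{CTV}
J.-L.\ Colliot-Th\'el\`ene and C.\ Voisin, {\em Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math.\ J.\ \textbf{161} (2012), 735--801.

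\bibitem[EL72]{EL}
R.\ Elman and T.\ Y.\ Lam, {\em Pfister forms and $K$-theory of fields}, J.\ Algebra \textbf{23} (1972), 181--213.

\bibitem[EW16]{EW}
H.\ Esnault and O.\ Wittenberg, {\em On the cycle class map for zero-cycles over local fields}, with an appendix by S.\ Bloch, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ \textbf{49} (2016), 483--520.

\bibitem[Ful98]{fulton}
W.\ Fulton, {\em Intersection theory}, second edition, Springer, 1998.

\bibitem[GL01]{GL}
T.\ Geisser and M.\ Levine, {\em The Bloch--Kato conjecture and a theorem of Suslin--Voevodsky}, J.\ reine angew.\ Math.\ \textbf{530} (2001), 55--103.

\bibitem[Hof95]{hoffmann}
D.\ W.\ Hoffmann, {\em Isotropy of quadratic forms over the function field of a quadric}, Math.\ Z.\ \textbf{220} (1995), 461--476.

\bibitem[Kah12]{kahn12}
B.\ Kahn, {\em Classes de cycles motiviques \'etales}, Algebra \& Number Theory \textbf{6} (2012), 1369--1407.

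\bibitem[Kah17]{kahn17}
B.\ Kahn, {\em Torsion order of smooth projective surfaces}, with an appendix by J.-L.\ Colliot-Th\'el\`ene, Comment.\ Math.\ Helv.\ \textbf{92} (2017), 839--857. Section numbers refer to arXiv:1605.01762.

\bibitem[MVW06]{MVW}
C.\ Mazza, V.\ Voevodsky and C.\ Weibel, {\em Lecture notes on motivic cohomology}, Clay Math.\ Monogr.\ \textbf{2}, AMS, 2006.

\bibitem[Mer08]{merkurjev}
A.\ Merkurjev, {\em Unramified elements in cycle modules}, J.\ London Math.\ Soc.\ \textbf{78} (2008), 51--64.

\bibitem[OU73]{OU}
F.\ Oort and K.\ Ueno, {\em Principally polarized abelian varieties of dimension two or three are Jacobian varieties}, J.\ Fac.\ Sci.\ Univ.\ Tokyo Sect.\ IA Math.\ \textbf{20} (1973), 377--381.

\bibitem[RSa18]{RSa}
A.\ Rosenschon and A.\ Sawant, {\em Rost nilpotence and \'etale motivic cohomology}, Adv.\ Math.\ \textbf{330} (2018), 420--432.

\bibitem[RS16]{RS}
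A.\ Rosenschon and V.\ Srinivas, {\em \'Etale motivic cohomology and algebraic cycles}, J.\ Inst.\ Math.\ Jussieu \textbf{15} (2016), 511--537.

\bibitem[SS10]{SS}
S.\ Saito and K.\ Sato, {\em A finiteness theorem for zero-cycles over $p$-adic fields}, Ann.\ of Math.\ \textbf{172} (2010), 1593--1639.

\bibitem[Vis22]{vishik}
A.\ Vishik, {\em Isotropic motives}, J.\ Inst.\ Math.\ Jussieu \textbf{21} (2022), 1271--1330.

\bibitem[Voe03]{voe03}
V.\ Voevodsky, {\em Motivic cohomology with $\Z/2$-coefficients}, Publ.\ Math.\ IH\'ES \textbf{98} (2003), 59--104.

\bibitem[Voe11]{voe11}
V.\ Voevodsky, {\em On motivic cohomology with $\Z/l$-coefficients}, Ann.\ of Math.\ \textbf{174} (2011), 401--438.

\bibitem[Voi12]{voisin12}
C.\ Voisin, {\em Degree $4$ unramified cohomology with finite coefficients and torsion codimension $3$ cycles}, in: Geometry and arithmetic, EMS Ser.\ Congr.\ Rep., 2012, 347--368.

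\bibitem[Voi15]{voisin15}
C.\ Voisin, {\em Unirational threefolds with no universal codimension $2$ cycle}, Invent.\ Math.\ \textbf{201} (2015), 207--237.

\bibitem[Voi17]{voisin17}
C.\ Voisin, {\em On the universal $\CH_0$ group of cubic hypersurfaces}, J.\ Eur.\ Math.\ Soc.\ \textbf{19} (2017), 1619--1653.

\end{thebibliography}
\end{document}
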